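\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\newtheorem*{theorem*}{Theorem}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\ind}{\downarrow}
\newcommand{\cl}[1]{\overline{#1}}
\newcommand{\E}{\mathbb{E}}
\DeclareMathOperator{\Cb}{Cb}
\DeclareMathOperator{\Aut}{Aut}

\title{Pairwise Independence on Transformations\\ with Countably Many Ergodic Self-Joinings}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove that a weakly mixing transformation with a pairwise independent self-joining other than the product has a continuum of ergodic two-fold self-joinings, forming a chain of positive operators. This answers the question of del Junco and Rudolph on pairwise independence for all weakly mixing transformations with countably many ergodic self-joinings, and for all two-fold distally simple ones.
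\end{abstract}

\section{Introduction}

Mixing rank-one transformations, among them Ornstein's examples \cite{Or72} and the stochastic staircases of Creutz \cite{Cr}, have very few self-joinings \cite{Ru79}, \cite{Ki88} and are mixing of all orders \cite{Ka84}, \cite{Ry93}. Both facts reflect one property: every pairwise independent self-joining is the product measure. Such a transformation is called \emph{pairwise independently determined}, or PID. Del Junco and Rudolph \cite{JR87} asked whether every weakly mixing transformation of zero entropy is PID.

Rokhlin's multiple mixing problem, which would follow from a positive answer, was recently solved by OpenAI \cite{OA26}. That proof builds arrays out of commuting time shifts, so it applies to limits of off-diagonal measures and leaves the question of del Junco and Rudolph open.

The PID property is known for weakly mixing transformations with singular spectrum \cite{Ho91}, for mixing transformations of finite rank \cite{Ry93} and for weakly mixing two-fold quasi-simple flows \cite{RT06}. Janvresse and de la Rue \cite{JdlR08} excluded joinings of finite-valued processes in which one coordinate is a continuous function of the other two. Three-fold simplicity implies simplicity of all orders \cite{Ki92}, \cite{GHR92}. Ryzhikov showed that two-fold minimal self-joinings together with three-fold mixing give minimal self-joinings of all orders (\cite{Ry97}, see also \cite{Ry26}), and by \cite{OA26} ordinary mixing now suffices there.

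Our main result makes no assumption on the spectrum, the rank or the form of the joinings.

\begin{theorem*}[Theorem \ref{T:main}]
Let $T$ be weakly mixing. Either $T$ is PID, or $T$ has ergodic two-fold self-joinings $\lambda_s$, $0<s<1$, whose Markov operators are positive and strictly increasing in $s$. The $\lambda_s$ can be chosen to be diagonal on any given PID factor.
\end{theorem*}

Thus $T$ is PID as soon as it has fewer than continuum many ergodic self-joinings, even when these are counted modulo the centralizer. Every weakly mixing two-fold distally simple transformation is PID, so the theorem of Ryzhikov and Thouvenot \cite{RT06} on flows holds for single transformations. The PID property also passes to weakly mixing extensions with countably many relative ergodic self-joinings.

The main new ingredient is Theorem \ref{T:nopoints}. We discard the extensions that cannot take part in a pairwise independent dependence, and show that in zero entropy what remains has no indivisible pieces. An indivisible piece would carry a bundle of compact abelian groups. We show that such a bundle gives rise to a single group automorphism with a non-distal factor of zero entropy, and no such automorphism exists.

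Several ideas are borrowed. Viewing conditional independence as forking comes from model theory \cite{BY06}. The dimension in Section \ref{S:closures} is Lascar's rank, the closure in Section \ref{S:inert} is modelled on Hrushovski's closure at a regular type, and Section \ref{S:groups} adapts the Zilber--Hrushovski group configuration; see \cite{Pi96} for all three. Lemmas \ref{L:two} and \ref{L:four} are forms of the positivity argument of King \cite{Ki92}. A countable abelian group on which time acts by one automorphism also appears in \cite{OA26}, where it is obtained differently. We use no result of that paper.

We do not settle the question of del Junco and Rudolph for transformations that do have such a chain of self-joinings.

\section{Preliminaries}

\subsection{Dynamical Systems}

A \textbf{system} is a standard probability space with an invertible measure-preserving transformation, always written $T$. A \textbf{factor} is an invariant sub-$\sigma$-algebra, modulo null sets. We use one letter for a system and its $\sigma$-algebra, write $AB$ for $A\vee B$, and write $1$ for the trivial factor. A \textbf{copy of $A$ over $C$} is a factor $A'$ together with an isomorphism $AC\to A'C$ that is the identity on $C$ and takes $A$ to $A'$.

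Two ergodic systems with a common factor $C$ can be \textbf{glued over $C$}, that is, placed in one ergodic system so that they agree on $C$. One takes a typical ergodic component of the relatively independent joining.

\subsection{Joinings}

An $n$-fold \textbf{self-joining} of $X$ is an invariant measure on $X^n$ with the given marginals. The system is \textbf{PID} when for every $n$ the product measure is the only $n$-fold self-joining whose two-dimensional marginals are all products. Factors and inverse limits of PID systems are PID. Bernoulli shifts are not, so by Sinai's theorem an ergodic PID system has zero entropy.

A two-fold self-joining $\lambda$ is determined by its \textbf{Markov operator} $P$ on $L^2(X)$, given by $\langle Pf,g\rangle=\int f\otimes\bar g\,d\lambda$. Positivity and order for these operators are meant in the Hilbert space sense.

\subsection{Conditional Independence}

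We write $A\perp_C D$ when $A$ and $D$ are conditionally independent given $C$, and $A\perp D$ when $C=1$. The \textbf{chain rule} says that $A\perp_C DE$ if and only if $A\perp_C D$ and $A\perp_{CD}E$. If $A\perp_C D$ then $AC\cap DC=C$.

\begin{definition}
The \textbf{canonical base} $\Cb(A/D)$ is the factor generated by the functions $\E(f|D)$, $f\in L^2(A)$. It is the smallest factor $\beta\subset D$ with $A\perp_\beta D$.
\end{definition}

\begin{lemma}\label{L:conj}
Let $A$ and $D$ be factors of an ergodic system. In some ergodic extension there are copies $A_1,A_2,\ldots$ of $A$ over $D$ with $\Cb(A/D)\subset\bigvee_i A_i$.
\end{lemma}
\begin{proof}
Form the infinite relatively independent power of the system over $D$. For $f$ in a countable dense set of bounded functions on $A$, the averages of the copies of $f$ converge almost surely to $\E(f|D)$. This remains true on almost every ergodic component, and almost every component has the original marginals.
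\end{proof}

\subsection{Distal Extensions}

We use the following parts of the Furstenberg--Zimmer theory (\cite{Gl03} Chapters 9 and 10, \cite{KL16} Chapter 3). They do not require ergodicity.
\begin{itemize}
\item[(D1)] For each factor $C$ of $\Omega$ there is a largest factor $C^d$ that is distal over $C$. It contains the invariant sets, and $\Omega\to C^d$ is relatively weakly mixing. The map $C\mapsto C^d$ is monotone and idempotent, and $A\subset C^d$ if and only if $AC\to C$ is distal.
\item[(D2)] If $AC\to C$ is relatively weakly mixing then $A\perp_C C^d$.
\item[(D3)] If $AC\to C$ is relatively weakly mixing and $A\perp_C D$ then $ACD\to CD$ is relatively weakly mixing. Countable relatively independent powers of a relatively weakly mixing extension of an ergodic system are ergodic.
\end{itemize}
In particular, if $W$ is weakly mixing and $W\perp D$ then $W\perp D^d$.

\section{Closures and Dimension}\label{S:closures}

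Throughout this section the ambient system $\Omega$ and its extensions belong to one fixed class: either all ergodic systems, or all ergodic systems of zero entropy.

\subsection{Closures}

\begin{definition}
A \textbf{closure} assigns to each factor $C$ of each $\Omega$ a factor $\cl C\supset C^d$ in such a way that
\begin{itemize}
\item[(C1)] $C\mapsto\cl C$ is monotone and idempotent;
\item[(C2)] whether $A\subset\cl C$ depends only on the isomorphism class of the extension $AC\to C$; and
\item[(C3)] if $A\perp_C D$ then $A\perp_{\cl C}\cl{CD}$.
\end{itemize}
We call $C$ \textbf{closed} when $\cl C=C$. We call $A$ \textbf{free} over $C$ when $AC\cap\cl C=C$.
\end{definition}

Every factor is free over a closed factor, and free extensions are relatively weakly mixing.

The map $C\mapsto C^d$ is a closure. To check (C3), put $C_1=AC\cap C^d$. Then $AC\to C_1$ is relatively weakly mixing and $A\perp_{C_1}D$. By (D3) and (D2) we have $A\perp_{C_1D}(CD)^d$. Hence $A\perp_{C_1}(CD)^d$, and so $A\perp_{C^d}(CD)^d$.

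Fix any closure for the rest of the section.

\begin{lemma}\label{L:free}
Let $C\subset D$.
\begin{itemize}
\item[(i)] $\cl C\perp_{D\cap\cl C}D$.
\item[(ii)] If $A$ is free over $C$ and $A\perp_C D$, then $A\perp_C\cl D$ and $A$ is free over $D$. If $D$ is also free over $C$ then so is $AD$.
\end{itemize}
\end{lemma}
\begin{proof}
By (C2), every copy of $\cl C$ over $D$ lies in the closure of $C$. So Lemma \ref{L:conj} gives $\Cb(\cl C/D)\subset D\cap\cl C$, which is (i).

For (ii), we have $A\perp_C\cl C$ by (i) and $A\perp_{\cl C}\cl D$ by (C3). Thus $A\perp_C\cl D$, and so $AD\cap\cl D=D$. Consequently $AD\cap\cl C=D\cap\cl C$.
\end{proof}

\subsection{Independence}

\begin{definition}
Factors are \textbf{independent over $C$} when they are conditionally independent given $\cl C$. For two factors we write $A\ind_C D$.
\end{definition}

The following rules will be used without further comment.

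\begin{lemma}\label{L:rules}
The relation $A\ind_C D$ is symmetric, follows from $A\perp_C D$, and is unaffected by enlarging $\Omega$. Moreover:
\begin{itemize}
\item[(i)] $A\ind_C D$ if and only if $\E(f|\cl{CD})=\E(f|\cl C)$ for all $f\in L^2(A)$. In that case $\cl{AC}\ind_C\cl{CD}$ and $\cl{AC}\cap\cl{CD}=\cl C$.
\item[(ii)] $A\ind_C DE$ if and only if $A\ind_C D$ and $A\ind_{CD}E$.
\item[(iii)] Two systems $\Omega$, $\Omega'$ containing $C$ can be glued over $C$ so that $\Omega\ind_C\Omega'$.
\end{itemize}
\end{lemma}
\begin{proof}
By Lemma \ref{L:free}(i), enlarging $\Omega$ does not change $\E(f|\cl C)$ for $f\in L^2(\Omega)$. The implication from $\perp_C$ is (C3). Statement (i) follows by applying (C3) over the base $\cl C$ to each side in turn, and (ii) follows from (i). For (iii), glue in any way, take the relatively independent square of the result over $\cl C$, and use $\Omega$ in the first coordinate and $\Omega'$ in the second.
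\end{proof}

\begin{lemma}\label{L:two}
Suppose $C\subset D$ and $A\not\ind_C D$. Let $A'$ be the second copy of $A$ in the relatively independent square of $\Omega$ over $\cl D$. Then $A\ind_D A'$ and $A\not\ind_C A'$.
\end{lemma}
\begin{proof}
By Lemma \ref{L:free}(ii), passing to the square changes neither $\cl D$ nor $\cl C$. Choose a bounded real $f$ on $A$ with $g=\E(f|\cl D)-\E(f|\cl C)\ne0$. The conditional covariance of $f$ and its copy, given $\cl C$, is $\E(g^2|\cl C)\neq0$.
\end{proof}

\begin{lemma}\label{L:four}
Suppose $W,Z,A$ are pairwise independent, but not independent, over $D$. Then in some extension there are copies $A_1=A,A_2,A_3,A_4$ of $A$ over $D$ such that any three are independent over $D$ and the four together are not.
\end{lemma}
\begin{proof}
Apply Lemma \ref{L:two} to $ZA$ and $D\subset DW$. This gives a copy $Z'A'$ with $ZA\not\ind_D Z'A'$. Each of $Z'$ and $A'$ is independent of $W$ over $D$, hence of $WZA$. By symmetry any three of $Z,A,Z',A'$ are independent over $D$. Therefore $AA'\not\ind_D ZZ'$.

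Now apply Lemma \ref{L:two} to $AA'$ and $D\subset DZZ'$. Each of $A$ and $A'$ is independent of $ZZ'$ over $D$, so the same reasoning shows that $A$, $A'$ and their two new copies have the required properties.
\end{proof}

\subsection{Dimension}

\begin{definition}
A \textbf{step} for $A$ is a pair $C\subset D$ with $A\not\ind_C D$. The \textbf{dimension} $\dim(A/C)$ is the supremum of the lengths $n$ of chains of steps $C=C_0\subset C_1\subset\cdots\subset C_n$ for $A$, taken in all systems containing a copy of $AC$. A \textbf{point over $C$} is a factor $e$ with $\dim(e/C)=1$.
\end{definition}

\begin{lemma}\label{L:dim}
\begin{itemize}
\item[(i)] $\dim(A/C)=0$ if and only if $A\subset\cl C$.
\item[(ii)] If $A\ind_C D$ then $\dim(A/CD)=\dim(A/C)$. Otherwise $\dim(A/CD)+1\le\dim(A/C)$.
\item[(iii)] $\dim(AB/C)=\dim(A/C)+\dim(B/AC)$.
\end{itemize}
\end{lemma}
\begin{proof}
(i) If $A\subset\cl C$ there are no steps. Otherwise $C\subset AC$ is one.

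(ii) A chain over $CD$ becomes a chain over $C$ when its first term is replaced by $C$. If $A\not\ind_C D$, we can instead put $C$ in front of it. Now let $A\ind_C D$, and glue a chain over $C$ to $\Omega$ so that $C_n\ind_{AC}D$. Then $D\ind_C AC_n$, so $A\ind_{C_i}D$ for every $i$. It follows that the factors $C_iD$ form a chain of steps.

(iii) If $C_{i-1}\subset C_i$ is a step for $AB$, then either it is a step for $A$, or $AC_{i-1}\subset AC_i$ is a step for $B$. This gives the upper bound. For the lower bound, glue a chain $C_0\subset\cdots\subset C_m$ for $A$ so that $C_m\ind_{AC}B$. By (ii), $\dim(B/AC_m)=\dim(B/AC)$. If $AC_m\subset D_1\subset\cdots\subset D_k$ is a chain for $B$, then $C_0\subset\cdots\subset C_m\subset D_1\subset\cdots\subset D_k$ is a chain for $AB$.
\end{proof}

In particular, $A\subset\cl{CB}$ implies $\dim(A/C)\le\dim(B/C)$. Combining Lemmas \ref{L:dim} and \ref{L:free}, we get the following alternative for a point $e$ over $C$ that is free over $C$:
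\begin{equation}\label{E:dich}
\text{for every } D\supset C,\quad\text{either}\quad e\subset\cl D\quad\text{or}\quad e\perp_C\cl D .
\end{equation}

\begin{definition}
A step $C\subset D$ for $A$ \textbf{splits} when in some extension there are factors $C\subset E\subset D'$ such that $D\subset D'$, $A\ind_D D'$, and both $C\subset E$ and $E\subset D'$ are steps for $A$.
\end{definition}

By Lemma \ref{L:dim}(ii), a step with $\dim(A/C)=\dim(A/D)+1<\infty$ does not split.

\begin{proposition}\label{P:linear}
Let $C\subset D$ be a step for $A$ that does not split, and let $\beta=\Cb(A/\cl D)$. Then $\beta$ is a point over $C$, $\beta\subset\cl{CA}$, and $A\ind_{C\beta}D$.
\end{proposition}
\begin{proof}
The last assertion holds by the definition of $\beta$, and $\beta\not\subset\cl C$ because $C\subset D$ is a step. We first note that
\begin{equation}\label{E:star}
\text{if } C\subset E \text{ is a step for $A$ and } A\ind_D E,\text{ then }\beta\subset\cl E .
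\end{equation}
Indeed, $E\subset DE$ cannot be a step, so $\E(f|\cl E)=\E(f|\cl{DE})=\E(f|\cl D)$ for $f\in L^2(A)$.

Take $A'$ as in Lemma \ref{L:two}. Then \eqref{E:star} with $E=CA'$ gives $\beta\subset\cl{CA'}$. Since $A'$ is a copy of $A$ over $\cl D$, also $\beta\subset\cl{CA}$.

Finally let $C\subset E$ be any step for $\beta$, glued so that $E\ind_{C\beta}\Omega$. Then $A\ind_D E$. Also $C\subset E$ is a step for $A$, because $\beta\subset\cl{CA}$. By \eqref{E:star} we get $\beta\subset\cl E$, so no second step for $\beta$ can follow.
\end{proof}

\section{Inert Extensions}\label{S:inert}

In this section and the next, all systems have zero entropy and $X$ is a fixed weakly mixing system. Zero entropy passes to factors, to countable joinings and to almost all ergodic components, so none of our constructions leaves this class. We write $\ind^d$, and say \textbf{$d$-independent}, for independence with respect to the closure $C\mapsto C^d$.

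\begin{definition}
A factor $A$ is \textbf{inert} over $C$ when the following holds in every ergodic system containing a copy of $AC$. If $D\supset C$, if $W$ is a copy of $X$ with $W\perp D$, and if $W,Z,A$ are pairwise $d$-independent over $D$, then $W,Z,A$ are $d$-independent over $D$.
\end{definition}

Clearly $A$ remains inert when $C$ is enlarged.

\begin{lemma}\label{L:inert}
\begin{itemize}
\item[(i)] If $A$ is inert over $C$ and $A'\subset(AC)^d$, then $A'$ is inert over $C$.
\item[(ii)] If $A$ is inert over $C$ and $A'$ is inert over $AC$, then $AA'$ is inert over $C$.
\item[(iii)] A countable join of factors inert over $C$ is inert over $C$.
\item[(iv)] If $A$ is inert over $CE$ and $A\ind^d_C E$, then $A$ is inert over $C$.
\end{itemize}
\end{lemma}
\begin{proof}
In each case let $D,W,Z$ be as in the definition, for the factor being tested.

(i) Glue in $A$ so that $A\ind^d_{A'C}DWZ$. Then $W,Z,A$ are pairwise $d$-independent over $D$. Hence $W\ind^d_D ZA$, and so $W\ind^d_D ZA'$.

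(ii) The factors $W,Z,A$ are $d$-independent over $D$. Hence $W\perp DA$, and $W,Z,A'$ are pairwise $d$-independent over $DA$. So $W\ind^d_{DA}ZA'$, and therefore $W\ind^d_D ZAA'$.

(iii) Finite joins are covered by (ii), and conditional independence passes to increasing unions.

(iv) Glue in $E$ so that $E\ind^d_{AC}DWZ$. Then $E\ind^d_D AWZ$. Hence $W\perp DE$, and $W,Z,A$ satisfy the same independence relations over $DE$ as over $D$.
\end{proof}

\begin{proposition}\label{P:closure}
Let $\cl C$ be the largest factor inert over $C$. Then $C\mapsto\cl C$ is a closure, and $A\ind^d_C D$ implies $A\ind_C D$.
\end{proposition}
\begin{proof}
Existence of $\cl C$, the inclusion $C^d\subset\cl C$, (C1) and (C2) follow from Lemma \ref{L:inert}(i)--(iii). It remains to show that $A\ind^d_C D$ implies $A\perp_{\cl C}\cl{CD}$.

Put $N=(AC)^d$, $E=\cl{CD}$ and $\beta=\Cb(E/N)$. In the infinite relatively independent power of $\Omega$ over $N$, which is ergodic, let $D_i,E_i$ be the copies of $CD,E$. The law of large numbers gives $\beta\subset\bigvee E_i$, so $\beta$ is inert over $\bigvee D_i$. The conditional law of $CD$ given $N$ is $C^d$-measurable, so $N\ind^d_C\bigvee D_i$. By Lemma \ref{L:inert}(iv), $\beta\subset\cl C$. Since $E\perp_\beta N$ and $\cl C\subset E$, we obtain $E\perp_{\cl C}N$.
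\end{proof}

From now on bars, $\ind$, dimension, points and freeness refer to this closure.

\section{Properties of Points}

Our goal in this section is Theorem \ref{T:nopoints}, which says that there are no points. We assume that one exists and build a group from it.

\subsection{Basic Technical Properties}

\begin{definition}
A \textbf{triangle} over $C$ is a triple $a,x,y$ of points over $C$ that are pairwise independent over $C$ and satisfy $\dim(axy/C)=2$.
\end{definition}

Each member of a triangle lies in the closure of $C$ and the other two. The next lemma makes part of it measurable with respect to their separate closures.

\begin{lemma}\label{L:functional}
Let $a,x,y\subset\Omega$ be a triangle over $C$. In some extension there is $B\supset C$ with $B\ind_C\Omega$ and
\[
\cl{By}\cap\big(\cl{Ba}\vee\cl{Bx}\big)\not\subset\cl B .
\]
\end{lemma}
\begin{proof}
Take a copy $a',x'$ of $a,x$ over $Cy$ with $a'x'\ind_{Cy}\Omega$. Then $a'\ind_C\Omega$, $x'\ind_C\Omega$ and $\dim(axa'x'/C)=3$. Consequently
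\[
\dim(xx'/C)=\dim(xx'/Ca)=2,\qquad\dim(xx'/Caa')=1 .
\]
By Proposition \ref{P:linear} there is a point $\beta\subset\cl{Caa'}$ over $C$ with $\dim(xx'/C\beta)=1$. Put $B=C\beta$.

Since $\dim(xx'/Ca)=2$, we have $\beta\not\subset\cl{Ca}$. So $\dim(a\beta/C)=2$, and hence $a'\subset\cl{Ba}$. Therefore $\dim(\beta/\Omega)\geq\dim(a'/\Omega)=1$, which means that $B\ind_C\Omega$. Now $\dim(x/B)=1=\dim(xx'/B)$, so $x'\subset\cl{Bx}$.

Let $D=\cl C\vee axa'x'$ and $\tilde y=\Cb(y/D)$. Then $\tilde y\subset D\subset\cl{Ba}\vee\cl{Bx}$. Every copy of $y$ over $D$ lies in $\cl{Cax}\cap\cl{Ca'x'}$. This intersection is $\cl{Cy}$, because $ax\ind_{Cy}a'x'$. By Lemma \ref{L:conj}, $\tilde y\subset\cl{Cy}$.

If $\tilde y\subset\cl B$, then $\tilde y\subset\cl{Cy}\cap\cl B=\cl C$, so $y\ind_C D$. As $y\subset\cl D$, this would give $y\subset\cl C$, which is false.
\end{proof}

\begin{lemma}\label{L:haar}
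Let $p,p'$ be independent random elements of a Polish group with the same law $\eta$. If $p^{-1}p'$ is independent of $p$, then $\eta$ is Haar measure on a coset of a compact subgroup.
\end{lemma}
\begin{proof}
Let $\check\eta$ be the law of $p^{-1}$, and let $\nu=\check\eta*\eta$ be the law of $p^{-1}p'$. The hypothesis gives $\eta*\nu=\eta$, so $\nu*\nu=\nu$. An idempotent probability measure on a Polish group is Haar measure on a compact subgroup $K$ (\cite{Pa67} Theorem III.3.1). Thus $\eta$ is right $K$-invariant. It lives on a single coset, because $p^{-1}p'\in K$ almost surely.
\end{proof}

\subsection{Affine Points}\label{S:groups}

\begin{definition}
An extension $Y\to B$ is \textbf{affine} when, for some Polish group $\Gamma$, it can be realized on $B\times\Gamma$ so that
\begin{itemize}
\item[(i)] the conditional measure over $b$ is Haar measure on a left coset $Y_b$ of a compact subgroup $K_b$; and
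\item[(ii)] $T(b,y)=(Tb,\alpha'(b)\,y\,\alpha(b)^{-1})$ for measurable $\alpha,\alpha':B\to\Gamma$.
\end{itemize}
If in addition $Y$ is a point over $B$ and is free over $B$, we call it an \textbf{affine point}.
\end{definition}

The \textbf{group bundle} $K\to B$ of $Y$ has fibres $K_b$ and transformation $(b,k)\mapsto(Tb,\alpha(b)k\alpha(b)^{-1})$. It is the factor $y^{-1}y'$ of the relatively independent square of $Y$, and it is conditionally independent of $y$. By Lemmas \ref{L:free} and \ref{L:dim}, the group bundle of an affine point is an affine point. By the same lemmas, if $Y$ is an affine point over $B$, $B\subset D$ and $Y\perp_B D$, then $DY$ is an affine point over $D$.

\begin{proposition}\label{P:group}
Let $a,x,y$ be a triangle over $C$. In some extension there are $B\supset C$ with $a\ind_C B$ and an affine point $Y$ over $B$ with $\cl Y=\cl{Ba}$.
\end{proposition}
\begin{proof}
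Apply Lemma \ref{L:functional}, and then apply it again over the new base with $x$ and $y$ interchanged. The first conclusion persists, because the second base is independent of everything constructed before it. We obtain a closed $B$ over which $a,x,y$ is still a triangle, and such that, with $A=\cl{Ba}$, both
\[
U=\cl{Bx}\cap(A\vee\cl{By})\qquad\text{and}\qquad U'=\cl{By}\cap(A\vee\cl{Bx})
\]
are strictly larger than $B$. Thus $U$ and $U'$ are points over $B$, and $\cl U=\cl{Bx}$. The factors $A,U,U'$ are pairwise conditionally independent given $B$.

Lemma \ref{L:free}(i) gives $\cl{Bx}\perp_U(A\vee\cl{By})$, and hence $(A\vee\cl{Bx})\perp_{AU}(A\vee\cl{By})$. Both sides contain $U'$, so $U'\subset AU$. By symmetry $AU=AU'$.

The extensions $U\to B$ and $U'\to B$ are nontrivial and relatively weakly mixing, so their fibres are nonatomic. By Rokhlin's skew product theorem we may realize them on $B\times[0,1]$, with fibre coordinates $u,u'$ and cocycles $\alpha,\alpha'$ taking values in $\Gamma=\Aut[0,1]$. The equality $AU=AU'$ says that $u'=\phi u$ for an $A$-measurable element $\phi$ of $\Gamma$. It satisfies $\phi\circ T=\alpha'\phi\alpha^{-1}$. Let $Y$ be the factor generated by $B$ and $\phi$. Since $U\neq U'$ we have $B\ne Y\subset A$. So $Y$ is a point, it is free over $B$, and $\cl Y=A$.

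It remains to show that the conditional law of $\phi$ is Haar measure on a coset. Adjoin a copy $\phi_1$ of $\phi$ that is relatively independent of everything else over $B$. The factor $B$ stays closed. Put $h=\phi^{-1}\phi_1$, and let $H$ be the factor generated by $B$ and $h$.

Work conditionally on $b$. In the equation $u=\phi^{-1}u'$, the variable $u'$ is independent of $\phi$ and also of $u$. So for almost every $t\in[0,1]$ the variable $\phi^{-1}t$ is uniformly distributed. Now $\phi_1u$ is uniform, and $\phi$ is independent of $(u,\phi_1)$. It follows that $hu=\phi^{-1}(\phi_1u)$ is uniform and independent of $u$.

The factor $F$ generated by $B$ and $(u,hu)$ therefore has $\dim(F/B)=2$. Since $U\perp_B H$, we have $\dim(F/H)=1$ and $U\perp_B\cl H$. So the conditional law of $(u,hu)$ given $\cl H$ is the measure on the graph of $h$, which determines $h$. By Proposition \ref{P:linear}, $H$ is a point over $B$.

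The factor $YH$ contains $\phi$ and $\phi_1$, so $\dim(YH/B)=2$. Thus $Y\ind_B H$, and so $Y\perp_B H$. Lemma \ref{L:haar}, applied in each fibre, finishes the proof.
\end{proof}

\subsection{Joinings of Affine Points}

\begin{lemma}\label{L:coset}
Let $B$ be closed and let $Y_1,\ldots,Y_n$ be affine points over $B$, with group bundles $K_i$. Then the conditional law of $(y_1,\ldots,y_n)$ given $b$ is Haar measure on a coset of a closed subgroup $H_b\subset\prod_iK_{i,b}$. The group bundle $H$ is free over $B$, and $\dim(H/B)=\dim(Y_1\cdots Y_n/B)$.
\end{lemma}
\begin{proof}
Renumber so that $Y_1,\ldots,Y_r$ is a maximal independent subfamily over $B$. Then $\dim(Y_1\cdots Y_n/B)=r$. Let $p=(y_1,\ldots,y_n)$, let $p'$ be a relatively independent copy over $B$, and put $h=p^{-1}p'$. The factor $B$ stays closed, and $h_1,\ldots,h_r$ are independent points over it.

Let $j>r$. The conditional law $\eta$ of $(y_1,\ldots,y_r,y_j)$ is not the product of its marginals. Translate $\eta$ into the product of the corresponding groups. Then $\hat\eta(\rho)\neq0$ for some nontrivial irreducible representation $\rho$. The law of $(h_1,\ldots,h_r,h_j)$ has Fourier coefficient $\hat\eta(\rho)^*\hat\eta(\rho)\ne0$ at $\rho$, so it is not Haar measure either. By \eqref{E:dich}, $h_j$ lies in the closure of $Bh_1\cdots h_r$.

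Hence $h$ has dimension $r$ over $B$, while $(p,h)$ has dimension $2r$. So $p$ and $h$ are conditionally independent given $B$, and Lemma \ref{L:haar} applies.
\end{proof}

\begin{corollary}
The groups $K_b$ of an affine point are abelian.
\end{corollary}
\begin{proof}
Apply Lemma \ref{L:coset} to $(k,k^{-1})$ inside the group bundle. The graph of inversion is a coset containing the identity, so inversion is a homomorphism.
\end{proof}

We write these groups additively from now on. Their characters can be enumerated measurably in $b$, by the Lusin--Novikov theorem.

The next lemma requires only that the base be distally closed. This matters because a factor independent of $X$ can lose that independence under the inert closure, but not under the distal closure.

\begin{lemma}\label{L:stab}
Let $B=B^d$ and let $Y_1,\ldots,Y_n$ be affine points over $B$. For almost every $b$, the group of translations in $\prod_iK_{i,b}$ that preserve the conditional law of $(y_1,\ldots,y_n)$ projects onto each $K_{i,b}$.
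\end{lemma}
\begin{proof}
By freeness $Y_i\perp_B\cl B$. So Lemma \ref{L:coset} applies over $\cl B$, and gives a subgroup $H$ that projects onto each $K_{i,b}$. It suffices to show that $H$ depends only on $b$, since the conditional law given $b$ is then a mixture of $H$-invariant measures.

Let $B^*$ be the relatively independent square of $\cl B$ over $B$. It is ergodic because $B=B^d$. Over $B^*$ we have two copies $H,H'$ of the subgroup. Adjoin conditionally independent Haar distributed elements $h\in H$ and $h'\in H'$. By Lemma \ref{L:free}, $B^*$ is closed in the resulting system. With $r$ and the numbering as in Lemma \ref{L:coset}, each of $h$ and $h'$ has dimension $r$ over $B^*$.

Put $u=h+h'$. It is Haar distributed on $H+H'$, and each coordinate $u_i$ is an affine point over $B^*$. Fix $j>r$. The projection of $H$ to the coordinates $1,\ldots,r,j$ is a proper subgroup, so some nontrivial character annihilates it. For given $b$ there are only countably many characters, and $H,H'$ are independent and identically distributed. Hence with positive probability one character annihilates the projections of both $H$ and $H'$. By ergodicity, the projection of $H+H'$ is almost surely proper. By \eqref{E:dich}, $u_j$ lies in the closure of $B^*u_1\cdots u_r$.

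Thus $\dim(u/B^*)\le r=\dim(u/B^*h')$, so $u$ and $h'$ are conditionally independent given $B^*$. But given $h'$, the element $u$ is distributed on $h'+H$. Hence $H'\subset H$, and by symmetry $H=H'$. Two conditionally independent copies of $H$ agree only if $H$ depends on $b$ alone.
\end{proof}

\subsection{Nonexistence of Points}

\begin{proposition}\label{P:anchor}
If a point exists, then some ergodic system contains a copy $W$ of $X$, a factor $B\perp W$ and an affine point $Y$ over $B$ that is not independent of $W$.
\end{proposition}
\begin{proof}
Let $e$ be a point over $C$. We may assume that $C$ is closed, so that \eqref{E:dich} applies. Since $e$ is not inert over $C$, some system $\Omega_0$ contains $Ce$ together with $D,W,Z$ for which the definition of inertness fails. Then $e$ is not inert over $D$ either. Put $B_0=DZ$. We claim that
\begin{equation}\label{E:anchor}
W\perp B_0,\qquad e\not\subset\cl{B_0},\qquad e\subset\cl{B_0W}.
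\end{equation}
The first two statements follow from $W\ind^d_D Z$ and $e\ind^d_D Z$. If the third failed, \eqref{E:dich} would give $e\perp_C DZW$, and then $W,Z,e$ would be $d$-independent over $D$.

Lemma \ref{L:four}, for the distal closure, gives copies $e_1=e,e_2,e_3,e_4$ of $e$ over $D$. Any three are $d$-independent over $D$, and hence independent over $D$. The four are not $d$-independent, so $e_1\subset\cl{De_2e_3e_4}$ by \eqref{E:dich}. Thus $e_1,e_2,e_3$ is a triangle over $De_4$. Proposition \ref{P:group} now gives a system $\Omega_1$ containing $Ce$, a factor $B_1\supset C$ with $e\not\subset\cl{B_1}$, and an affine point $Y_1$ over $B_1$ with $\cl{Y_1}=\cl{B_1e}$.

Glue a fresh copy of $\Omega_0$ to $\Omega_1$ over $Ce$ so that $\Omega_0\ind^d_{Ce}\Omega_1$. By \eqref{E:dich} we have $e\perp_C B_1$, and therefore $B_1\ind^d_C\Omega_0$. Put $B=B_0B_1$. From \eqref{E:anchor} we obtain
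\[
W\perp B,\qquad e\not\subset\cl B,\qquad e\subset\cl{BW}.
\]
Hence $Y_1\not\subset\cl B$, and $Y=BY_1$ is an affine point over $B$ by \eqref{E:dich}. It lies in $\cl{BW}$. If it were independent of $W$, then $Y\perp_B W$, and it would lie in $\cl B$.
\end{proof}

We also need a classical fact about group automorphisms, whose proof we recall.

\begin{lemma}\label{L:rokhlin}
Let $\theta$ be an automorphism of a compact metrizable abelian group $L$ with Haar measure. Every zero entropy factor of $(L,\theta)$ is distal.
\end{lemma}
\begin{proof}
Let $\tau$ be the dual automorphism. Put $V_{p,j}=\ker(\tau^p-1)^j$, let $V_\infty$ be the union of these groups, and let $L_1$ be its annihilator. The map $\tau$ has no nonzero periodic point on $\hat L/V_\infty$. So $\theta$ is ergodic on $L_1$, and has completely positive entropy there \cite{Ro61}.

The Pinsker factor of a product is the product of the Pinsker factors, and $(k,u)\mapsto k+u$ is a factor map $L\times L_1\to L$. So if $\psi$ is measurable with respect to a zero entropy factor, then $\psi(k+u)$ does not depend on $u$. That is, $\psi$ is a function on $L/L_1$.

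Finally $L/L_1$ is distal. Indeed, for $\chi\in V_{p,j}$ the characters $\chi,\tau\chi,\ldots,\tau^{p-1}\chi$ span an invariant module of finite rank over the factor generated by $V_{p,j-1}$.
\end{proof}

\begin{theorem}\label{T:nopoints}
There are no points. Consequently every step splits.
\end{theorem}
\begin{proof}
The second statement follows from the first by Proposition \ref{P:linear}. Suppose that a point exists, and take $W,B,Y$ from Proposition \ref{P:anchor}. The systems in this proof need not be ergodic.

\smallskip\noindent\emph{An exchangeable base.} Let $\Lambda$ be the infinite relatively independent power of $WY$ over $W$, with coordinates $w$ and $(b_i,y_i)$, $i\ge1$. The group $\Sigma$ of finitely supported permutations of the indices acts on $\Lambda$ and commutes with $T$. By the Hewitt--Savage law, every $\Sigma$-invariant function is $W$-measurable.

Let $D=(\bigvee B_i)^d$. This factor is $\Sigma$-invariant, and we write $\xi$ for an element of its underlying space. Since $B\perp W$, we have $W\perp\bigvee B_i$ and $Y_j\perp_{B_j}\bigvee B_i$. By (D2) and (D3),
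\[
W\perp D\qquad\text{and}\qquad Y_j\perp_{B_j}D .
\]
In particular, $\Sigma$ acts ergodically on $D$.

\smallskip\noindent\emph{A bundle of groups.} Let $S_\xi\subset\prod_iK_{b_i}$ be the compact group of translations preserving the conditional law of $(y_i)_{i\geq1}$ given $\xi$. On almost every ergodic component of $\Lambda$, the factor $D$ is distally closed and the $DY_i$ are affine points over it. By Lemma \ref{L:stab}, the translations preserving the law of the first $n$ coordinates project onto each $K_{b_i}$. These groups decrease with $n$, so by compactness $S_\xi$ projects onto each $K_{b_i}$.

The factors $Y_1$ and $Y_2$ are conditionally independent copies over $W$, and $Y$ is not independent of $W$. As in Lemma \ref{L:two}, they are not independent of each other. So for a set of $\xi$ of positive measure, the conditional law of $(y_1,y_2)$ is not Haar measure. For these $\xi$, the projection of $S_\xi$ to $K_{b_1}\times K_{b_2}$ is proper.

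Let $\Lambda'$ be the space of pairs $(\xi,k)$, where $k$ is Haar distributed in $S_\xi$. Both $T$ and $\Sigma$ act on $\Lambda'$, by group isomorphisms between the fibres, and the two actions commute. The system $\Lambda'$ is a joining of $D$ with the copies $(b_i,k_i)$ of the group bundle $K$, so it has zero entropy. Let $R$ be its factor of $\Sigma$-invariant sets. Since $\Sigma$ is ergodic on $D$, we have $R\perp D$.

\smallskip\noindent\emph{A non-distal process.} There are measurable choices $\chi_b,\chi'_b$ of nontrivial characters of $K_b$ such that $\chi_{b_1}\otimes\chi'_{b_2}$ annihilates $S_\xi$ with positive probability. Put $f_i=\chi_{b_i}(k_i)$ and $f'=\chi'_{b_2}(k_2)$. For every $i\neq2$, the number $\E(f_if')$ equals that probability. Hence
\[
\psi=\E(f_1|R)=\lim_n\frac1n\sum_{i=1}^nf_i
\]
is not zero. Let $R_0\subset R$ be the factor generated by the functions $\psi_n=\psi\circ T^n$.

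The extension $K\to B$ is relatively weakly mixing, and $\E(f_1|B_1)=0$. If $R_0$ were distal, (D2) would give $\|\psi\|^2=\langle f_1,\psi\rangle=0$. So $R_0$ has zero entropy and is not distal. We will reach a contradiction with Lemma \ref{L:rokhlin} by showing that $R_0$ is a factor of a single group automorphism.

\smallskip\noindent\emph{A single automorphism.} Give each character $\gamma$ of $S_\xi$ the label $c_\xi(\gamma)\in\mathbb C^{\mathbb Z}$, where
\[
c_\xi(\gamma)_n=\int_{S_\xi}\psi_n(\xi,k)\,\overline{\gamma(k)}\,dk .
\]
Let $V_\xi$ be the group generated by the characters with nonzero label. We claim that, on a set of full measure, the labelled groups $V_\xi$ are all isomorphic.

By Bessel's inequality, the set
\[
E_m(\xi)=\{\gamma:\ |c_\xi(\gamma)_n|>1/m\text{ for some }|n|\le m\}
\]
is finite. For each ordering of $E_m(\xi)$, record the list of labels and the set of integer relations among its elements. The finite set of these records is a measurable function of $\xi$ with values in a standard Borel space. It is $\Sigma$-invariant, because $\psi$ is, and so it is almost surely constant.

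Thus for typical $\xi,\xi'$ and every $m$, there is a label-preserving bijection $E_m(\xi)\to E_m(\xi')$ that preserves the relations. There are finitely many such bijections for each $m$, and those for $m+1$ restrict to those for $m$. K\"onig's lemma gives a label-preserving isomorphism $V_\xi\to V_{\xi'}$, which proves the claim.

Fix $\xi$ such that $\xi$ and $T\xi$ are both typical. Composition with $T:S_\xi\to S_{T\xi}$ is an isomorphism $V_{T\xi}\to V_\xi$ that shifts the labels by one place. Precede it by a label-preserving isomorphism $V_\xi\to V_{T\xi}$. We obtain an automorphism $\tau$ of $V_\xi$ with
\[
c_\xi(\tau\gamma)_{n+1}=c_\xi(\gamma)_n\qquad\text{for all }\gamma\text{ and }n.
\]
Let $L$ be the dual group of $V_\xi$, which is a quotient of $S_\xi$, and let $\theta$ be the automorphism of $L$ dual to $\tau$. The functions $\psi_n(\xi,\cdot)$ are defined on $L$. Comparing Fourier coefficients gives
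\[
\psi_{n+1}(\xi,\cdot)=\psi_n(\xi,\cdot)\circ\theta .
\]
Since $R\perp D$, the joint law of these functions is the law of the process $(\psi_n)$ on $\Lambda'$. So $R_0$ is a factor of $(L,\theta)$, which is the desired contradiction.
\end{proof}

\section{Pairwise Independence and Chains of Self-Joinings}

\begin{theorem}\label{T:main}
Let $X$ be a weakly mixing system that is not PID, and let $X_0$ be a PID factor of $X$, possibly trivial. There are an ergodic extension $\Omega$ of $X$ and increasing factors $D_s=D_s^d\supset X_0$, $0<s<1$, with the following properties. The self-joinings of $X$ defined by
\[
\int f\otimes g\,d\lambda_s=\int\E(f|D_s)\,\E(g|D_s)
\]
are ergodic and are diagonal on $X_0$. Their Markov operators satisfy $0\le P_s\le P_t$ and $P_s\ne P_t$ whenever $s<t$.
\end{theorem}
\begin{proof}
For any increasing family $D_s=D_s^d\supset X_0$, the joinings are ergodic by (D1) and (D3), and they are diagonal on $X_0$. Also $\langle P_sf,f\rangle=\|\E(f|D_s)\|^2$ is nondecreasing in $s$. So we need only make the maps $f\mapsto\E(f|D_s)$ on $L^2(X)$ distinct.

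Suppose first that $X$ has positive entropy. By the theorems of Sinai and Ornstein, it has independent nontrivial Bernoulli factors $B_q$ indexed by the rationals $q\in(0,1)$. Their join is independent of the zero entropy factor $X_0$. Take $\Omega=X$ and $D_s=(X_0\vee\bigvee_{q<s}B_q)^d$. For $s<q<t$, the factor $B_q$ lies in $D_t$ and is independent of $D_s$.

Now let $X$ have zero entropy, and use the closure of Section \ref{S:inert} for this $X$. We first show that $X$ is not inert over $X_0$.

Since $X\times X$ is ergodic, $X$ has an ergodic pairwise independent self-joining that is not the product. Choose a minimal dependent family $X_1,\ldots,X_n$ of its coordinates, so that $n\geq3$. Put $W=X_1$ and $Z=X_2\cdots X_{n-1}$, and identify $X$ with $X_n$. Then $W,Z,X$ are pairwise independent. They are not $d$-independent over $1$, since $W\perp1^d$.

On the other hand, $W,Z,X_0$ are $d$-independent over $1$. Otherwise Lemma \ref{L:four} and weak mixing would give four copies of $X_0$ that are pairwise independent but not independent. Hence $W\perp X_0$, and $W,Z,X$ are pairwise $d$-independent, but not $d$-independent, over $X_0$. So $X$ is not inert over $X_0$. In other words, $X_0\subset X$ is a step for $X$.

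Start with the closed factors $C_0=\cl{X_0}$ and $C_1=X$ in $X$. We insert the dyadic rationals of $(0,1)$ one at a time. Suppose that the current system $\Omega_m$ contains closed factors $C_p$, increasing in $p$, such that consecutive ones form steps for $X$. Suppose the next index $q$ lies between the consecutive indices $q'<q''$.

By Theorem \ref{T:nopoints}, the step $C_{q'}\subset C_{q''}$ splits, say by $E\subset D'$. Glue these factors to $\Omega_m$ over $XC_{q''}$ so that $D'\ind_{XC_{q''}}\Omega_m$. As $X\ind_{C_{q''}}D'$, we get $D'\ind_{C_{q''}}\Omega_m$. In the new system put $C_q=\cl E$, replace $C_p$ by $\cl{C_pD'}$ for $p\geq q''$, and replace $C_p$ by $\cl{C_p}$ for $p\le q'$. For the old indices $p$, this enlarges $C_p$ without changing $\E(f|C_p)$ for any $f\in L^2(X)$. So consecutive factors still form steps.

Let $\Omega$ be the inverse limit of the $\Omega_m$, and let $C_q^\infty$ be the join of the successive versions of $C_q$. If $C_q$ is any one of these versions, then $X\perp_{C_q}C^\infty_q$. Lemma \ref{L:free}(ii), for the distal closure, gives $X\perp_{C_q}(C^\infty_q)^d$. Hence the maps $f\mapsto\E(f|(C_q^\infty)^d)$ on $L^2(X)$ are distinct for distinct $q$. Put
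\[
D_s=\bigcap_{q>s}(C_q^\infty)^d .
\]
Then $D_s^d=D_s$. If $s<t$, choose dyadic rationals with $s<q<q'<t$. Then $D_s\subset(C^\infty_q)^d\subset(C^\infty_{q'})^d\subset D_t$, and so $P_s\ne P_t$.
\end{proof}

\section{Examples of PID Transformations}

We finish with the classes of transformations to which Theorem \ref{T:main} applies most directly.

\subsection{Countably Many Self-Joinings}

The centralizer of $T$ acts on the two-fold self-joinings by moving one coordinate.

\begin{corollary}\label{C:count}
If the ergodic two-fold self-joinings of a weakly mixing transformation form fewer than continuum many orbits under the centralizer, then the transformation is PID.
\end{corollary}
\begin{proof}
If $P$ and $SP$ are both positive and $S$ is unitary, then $SP=P$ by uniqueness of the positive square root. So the joinings $\lambda_s$ of Theorem \ref{T:main} lie in distinct orbits.
\end{proof}

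\subsection{Distally Simple Transformations}

Following del Junco and Lema\'nczyk \cite{JL05}, a transformation is \textbf{two-fold distally simple} when every ergodic two-fold self-joining other than the product is a distal extension of each marginal. If these extensions are isometric it is \textbf{two-fold quasi-simple}, and if they are isomorphisms it is \textbf{two-fold simple}.

\begin{corollary}
Every weakly mixing two-fold distally simple transformation is PID.
\end{corollary}
\begin{proof}
Let $D=D^d$ in an ergodic extension of $X$, and let $X'$ be the second copy of $X$ in the relatively independent square over $D$. If $X\perp X'$, the associated operator is the projection onto the constants. Otherwise $X'\subset X^d$. Then $X'\ind^d_D X$ gives $X'\subset D$, and the operator is the identity. So at most two of the operators $P_s$ could be distinct.
\end{proof}

In particular, for a weakly mixing transformation, quasi-simplicity, simplicity and minimality of self-joinings each pass from order two to all orders.

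\subsection{Towers of Extensions}

\begin{corollary}
Let a weakly mixing system be the top of a countable well-ordered tower of factors $X_\alpha$, with joins at the limit ordinals. Suppose that $X_0$ is PID, and that each $X_{\alpha+1}$ has fewer than continuum many ergodic two-fold self-joinings diagonal on $X_\alpha$. Then the system is PID.
\end{corollary}
\begin{proof}
Use Theorem \ref{T:main} at successor ordinals. At limit ordinals, PID passes to the inverse limit.
\end{proof}

By Host's theorem \cite{Ho91}, the base $X_0$ can be any weakly mixing system with singular spectrum. It can also be any mixing rank-one transformation, such as a stochastic staircase.

All the transformations in this section inherit the known consequences of PID. If one of them is disjoint from two ergodic systems, then it is disjoint from their product \cite{JR87}. Their multiple ergodic averages $\frac1N\sum_{n\le N}f_1(T^nx)\cdots f_k(T^{kn}x)$ converge almost everywhere for bounded $f_i$ \cite{GHSY18}, whether or not $T$ is mixing.

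\begin{remark}
Corollary \ref{C:count} depends on the acting group. Let $\mathbb Q^\times$ act on the dual group of $\mathbb Q$, and let $\lambda$ be a two-fold self-joining. Its Fourier coefficients take a constant value $c_r$ on the nonzero points of each line $\{(-rq,q):q\in\mathbb Q\}$, $r\neq0$. Averaging over the line shows that $c_r$ is the mass of the graph of multiplication by $r$. Comparing Fourier coefficients, $\lambda$ is a convex combination of these graph joinings and the product measure. So there are only countably many ergodic self-joinings, although $(x,y,x+y)$ is pairwise independent. For a single transformation, examples of this kind are excluded by Lemma \ref{L:rokhlin}.
\end{remark}

\end{document}
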